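# Universality and tight hardness for nonnegative rank factorizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shitov proved that spaces of size-$k$ nonnegative factorizations are universal. We prove that universality already holds when $k$ is the ordinary rank of the matrix, the least possible value. A semialgebraic set described by a circuit of size $s$ is realized by a strictly positive matrix of rank $s^{1/2+o(1)}$, and the exponent $1/2$ is optimal. This proves Shitov's conjecture that deciding whether nonnegative rank equals rank is $\exists\mathbb R$-complete. The same construction shows that, under the Exponential Time Hypothesis, the exponent $O(k^2)$ in the known algorithms for nonnegative rank is optimal. The previous lower bound on this exponent was linear in $k$.

## 1. Introduction

Let $F\subseteq K$ be ordered fields and $M$ a nonnegative matrix over $F$. Following [S1], let $\operatorname{fact}_K(M,k)$ be the set of lexicographically decreasing tuples $(M_1,\dots,M_k)$ of nonnegative rank-one matrices over $K$ with sum $M$. The nonnegative rank $\operatorname{rank}_+(M,K)$ is the least number of nonnegative rank-one matrices over $K$ with sum $M$. It is at least $\operatorname{rank}M$.

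*Exact NMF* [V] is the problem of deciding whether a nonnegative rational matrix satisfies $\operatorname{rank}_+(M,\mathbb R)=\operatorname{rank}M$.

### Previous results

**Universality.** Shitov [S1] proved that the zero set of any polynomial in $[0,1]^n$ is strongly equivalent to some space $\operatorname{fact}(M,k)$. Over $\mathbb Q$, his construction takes polynomial time for polynomials written in unary. It follows that nonnegative rank is $\exists\mathbb R$-complete. Dobbins, Holmsen and Miltzow [DHM] gave a geometric proof of the analogue for nested polytopes. Neither result covers $k=\operatorname{rank}M$, a case explicitly left open in [S1].

**The case $k=\operatorname{rank}M$.** Vavasis [V] proved that Exact NMF is NP-hard and asked whether it lies in NP. Shitov [S2] found a matrix over a particular number field $F$ of degree 16 with
$$\operatorname{rank}M=\operatorname{rank}_+(M,\mathbb R)<\operatorname{rank}_+(M,F).$$
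He asked whether this can happen for $F=\mathbb Q$; the rational examples in [C+, S1] do not address this case. He also conjectured that it happens over every ordered field that is not real closed, and that Exact NMF is $\exists\mathbb R$-complete.

**Fixed $k$.** For $m\times n$ matrices, Arora, Ge, Kannan and Moitra [AGKM] solved Exact NMF in time $(mn)^{O(k^2)}$. Moitra [M] obtained the same bound for deciding $\operatorname{rank}_+\le k$ in general. (We suppress the polynomial dependence on the bit length of the entries.) The best lower bound we know of excludes time $(mn)^{o(k)}$ under the Exponential Time Hypothesis, ETH [AGKM].

### New results

A *circuit* over $F$ has input nodes $x_1,\dots,x_n$, constant nodes, and binary addition and multiplication nodes.

**Theorem 1.** Let $f_1,\dots,f_m\in F[x_1,\dots,x_n]$ be computed at nodes of a circuit with $s\ge2$ nodes. For an ordered extension $K$ of $F$, put
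$$S(K)=\{x\in K^n:\ 0\le x_i\le1 \text{ for all } i,\ \ f_1(x)\ge0,\dots,f_m(x)\ge0\}.$$
There are an integer $k\le\sqrt s\cdot2^{O(\sqrt{\log s})}$, a matrix $M$ over $F$, and matrices $M_1(x),\dots,M_k(x)$ over $F[x_1,\dots,x_n]$ such that:

1. $\operatorname{rank}M=k$, all entries of $M$ are positive, and $M$ has $O(k^2)$ rows and columns;
2. for every $K$, the map $x\mapsto(M_1(x),\dots,M_k(x))$ is a bijection from $S(K)$ onto $\operatorname{fact}_K(M,k)$;
3. each $x_i$ is an entry of some $M_j(x)$.

If $F=\mathbb Q$ and the polynomials are given as lists of monomials, with coefficients and exponents in binary, then such an $M$ can be computed in polynomial time.

By (2) and (3), the factorization space is the graph of a polynomial map on $S(K)$, up to a permutation of coordinates. This is a strong equivalence in the sense of [S1]. Taking the polynomials $f$ and $-f$ therefore recovers the theorem of [S1], now with $k=\operatorname{rank}M$.

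The exponent $1/2$ cannot be lowered. The size-$k$ factorizations of a real matrix of rank $k$ are parametrized by invertible $k\times k$ matrices, so they form a set of dimension at most $k^2$. Realizing the cube $[0,1]^s$ thus requires $k\ge\sqrt s$.

**Corollary 2.**

(a) Exact NMF is $\exists\mathbb R$-complete, even for matrices of positive integers bounded by a polynomial in the rank.

(b) Let $\alpha$ lie in the real closure $\overline F$ of $F$. There is a positive matrix $M$ over $F$ such that, for all fields $F\subseteq K\subseteq\overline F$, we have $\operatorname{rank}_+(M,K)=\operatorname{rank}M$ if and only if $\alpha\in K$.

(c) Every compact semialgebraic set is homeomorphic to $\operatorname{fact}_{\mathbb R}(M,\operatorname{rank}M)$ for some positive rational matrix $M$.

(d) Given a rational matrix $M$ and one rational point of $\operatorname{fact}_{\mathbb R}(M,\operatorname{rank}M)$, deciding whether this space has another point is $\exists\mathbb R$-complete.

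Parts (a) and (b) prove both conjectures of [S2]. In particular, Exact NMF is in NP if and only if $\mathrm{NP}=\exists\mathbb R$.

**Theorem 3.** Assume ETH. There is a constant $c>0$ with the following property. For every sufficiently large fixed $k$, no algorithm decides in time $O(N^{ck^2})$ whether a nonnegative rational matrix of rank $k$ and total bit length $N$ has nonnegative rank $k$.

In particular, there is no algorithm with running time $f(k)N^{o(k^2)}$, for any function $f$. The exponents in [AGKM] and [M] are therefore optimal up to a constant factor.

### Method and notation

If $M=WH$ has rank $k$ and inner dimension $k$, its size-$k$ factorizations have the form $(WX)(X^{-1}H)$, as in [V]. We choose $W$ and $H$ so that a trace inequality forces $X=I+tE$ and $X^{-1}=I-tE$, with $E^2=0$. This inequality plays the role of a stress in rigidity theory; compare [KK]. We can then impose arbitrary affine inequalities on each row and each column of $E$. The rest of the paper encodes computations in such constraints.

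We write $[q]=\{1,\dots,q\}$. The vectors $e_i$ are the standard basis vectors, and $\mathbf 1$ is the all-ones vector. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ make sense over any ordered field.

## 2. From linear constraints to factorizations

A *line constraint* on a matrix of unknowns is a weak affine inequality over $F$ whose unknowns all lie in one row or all lie in one column. An affine equation counts as two inequalities.

We say that a matrix $M$ over $F$ *realizes* a system of constraints *in rank $k$* if $M$ is entrywise positive, has rank $k$, and there are matrices $M_1,\dots,M_k$, polynomial over $F$ in the unknowns, such that:

- for every ordered extension $K$, they give a bijection from the solutions over $K$ onto $\operatorname{fact}_K(M,k)$;
- whenever $z$ is an unknown and $z\ge0$ is one of the constraints, a positive constant multiple of $z$ is an entry of some $M_j$, and different such unknowns use different rows.

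**Proposition 4.** Let $A$ and $B$ be matrices of unknowns of sizes $a\times b$ and $b\times c$. Consider a system consisting of the equation $AB=0$, the condition that all entries lie in $[-1,1]$, and $\nu$ line constraints, each on $A$ or on $B$. This system is realized in rank $k=2(a+b+c)$ by a matrix with $O(\nu+k^2)$ rows and columns.

### Step 1. A square-zero system

Let $\Delta=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}$, and associate with $(A,B)$ the $k\times k$ matrix
$$E=\begin{pmatrix}0&A\otimes\Delta&0\\0&0&B\otimes\Delta\\0&0&0\end{pmatrix}.$$
Its diagonal blocks have sizes $2a,2b,2c$. Since $\Delta^2=2\Delta$, we have $E^2=0$ if and only if $AB=0$.

Now regard $E$ as a matrix with zero diagonal and unknown off-diagonal entries. Let $\mathcal L$ be the following list of line constraints:

- $E_{ij}\ge0$ and $-E_{ij}\ge0$ for every off-diagonal position outside the blocks $(1,2)$ and $(2,3)$; we call these *zero positions*;
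- $-1\le E_{ij}\le1$ for all $i\ne j$;
- each $2\times2$ block corresponding to an entry of $A$ or $B$ has zero row sums and zero column sums, so is a multiple of $\Delta$;
- the original line constraints, imposed on the upper left entries of these $2\times2$ blocks.

A constraint on a single entry is listed both as a row constraint and as a column constraint.

The solutions $(A,B)$ correspond bijectively to the matrices $E$ that satisfy $\mathcal L$ and $E^2=0$. Every such $E$ has zero row sums and zero column sums.

Discard identically zero constraints. Scale each remaining one by a positive number so that the largest absolute value of its coefficients, including the constant term, is $1/2$.

### Step 2. The matrix $M$

Put $t=1/(3k^2)$. Since $k\ge6$, we have $kt\le1/18$.

To a constraint $c_0+\sum_{i\ne j}c_iE_{ij}\ge0$ on column $j$, assign the vector $w\in F^k$ with
$$w_j=tc_0,\qquad w_i=1+c_i\quad(i\ne j).$$
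To a constraint $c_0+\sum_{i\ne j}c_iE_{ji}\ge0$ on row $j$, assign the vector $h\in F^k$ with
$$h_j=tc_0,\qquad h_i=1-c_i\quad(i\ne j).$$
If $z\in K^k$ has $z_j=0$ and $\sum_i z_i=0$, then, respectively,
$$w\cdot(e_j+tz)=t\Big(c_0+\sum_{i\ne j}c_iz_i\Big),\qquad h\cdot(e_j-tz)=t\Big(c_0+\sum_{i\ne j}c_iz_i\Big).\tag{1}$$

Call the $k$ vectors $e_i+t\mathbf1$ *basic*. Define $W$ and $H$ as follows.

- The first row of $W$ is $(k,k-1,\dots,1)$. Its other rows are the basic vectors and all the vectors $w$.
- The first column of $H$ is $\mathbf1$. Its other columns are the basic vectors and all the vectors $h$.

Set $M=WH$. The basic vectors are linearly independent, so $W$, $H$ and $M$ have rank $k$.

We check that $M$ is positive. In a nonbasic row of $W$ or column of $H$, all coordinates lie in $[-t/2,k]$, and all but at most one are at least $1/2$. Two nonbasic vectors therefore have inner product at least $(k-2)/4-kt>0$. A basic and a nonbasic vector have inner product at least $-t/2+t(k-1-t)/2>0$. Two basic vectors clearly have positive inner product.

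### Step 3. The key inequality

**Lemma 5.** Let $x,y\in K^k$ satisfy $Wx\ge0$, $y^TH\ge0$ and $\sum_i x_i=\sum_i y_i=1$. Then $x\cdot y\le1$. If equality holds, there is an index $j$ with $x_j=y_j=1$ and $x_iy_i=0$ for all $i\ne j$.

*Proof.* If $(i,j)$ is a zero position, its two constraints on column $j$ give $(1-x_j)\pm x_i/2\ge0$. If $(j,i)$ is a zero position, its two constraints on row $j$ give $(1-y_j)\pm y_i/2\ge0$. For $i\ne j$, at least one of $(i,j)$ and $(j,i)$ is a zero position. Hence
$$|x_i|\le2(1-x_j)\quad\text{or}\quad|y_i|\le2(1-y_j)\qquad(i\ne j).\tag{2}$$
Both inequalities hold when $i$ and $j$ belong to the same diagonal block. These blocks have size at least 2, so $x_j,y_j\le1$ for all $j$.

The basic vectors give $x_i,y_i\ge-t$. Thus $\|x\|_1,\|y\|_1\le1+2kt$.

Suppose that $x\cdot y\ge1$. Then $\|y\|_\infty\ge1/(1+2kt)\ge1-2kt>t$, so $y_j\ge1-2kt$ for some $j$. The vector $v=y-e_j$ satisfies
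$$\|v\|_1=\|y\|_1+1-2y_j\le6kt\le\tfrac13.$$
Likewise $x=e_{j'}+u$ for some $j'$, with $\|u\|_1\le1/3$. If $j'\ne j$, then $x\cdot y\le\frac13+\frac13+\frac19<1$. So $j'=j$.

Put $\alpha=1-x_j\ge0$ and $\beta=1-y_j\ge0$. For every $i$ we have
$$|u_iv_i|\le2\alpha|v_i|+2\beta|u_i|.$$
This follows from (2) for $i\ne j$, and from $|u_j|=\alpha$ for $i=j$. Summing over $i$ gives
$$1\le x\cdot y=1-\alpha-\beta+u\cdot v\le1-\tfrac13(\alpha+\beta).$$
Hence $\alpha=\beta=0$ and $x\cdot y=1$. Now (2) gives $x_iy_i=0$ for $i\ne j$. ∎

### Step 4. Every solution gives a factorization

Let $E$ satisfy $\mathcal L$ and $E^2=0$. Let $x^{(j)}$ be column $j$ of $I+tE$, and let $y^{(j)}$ be row $j$ of $I-tE$, written as a column. Both have coordinate sum 1. Put
$$M_j=(Wx^{(j)})\,(y^{(j)T}H).\tag{3}$$
These matrices have rank one, and their sum is $W(I+tE)(I-tE)H=M$.

We check that $w\cdot x^{(j)}\ge0$ for every row $w$ of $W$.

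- If $w$ is basic, this holds because all coordinates of $x^{(j)}$ are at least $-t$.
- If $w$ comes from a constraint on column $j$, it holds by (1).
- Otherwise $w_j\ge1/2$, and $|w\cdot x^{(j)}-w_j|\le tk^2=1/3$.

The same argument gives $y^{(j)T}H\ge0$.

The $(1,1)$ entry of $M_j$ is within $1/3$ of $k+1-j$. So the tuple (3) is lexicographically decreasing and lies in $\operatorname{fact}_K(M,k)$.

The first column of $M_j$ is $Wx^{(j)}$, which determines $x^{(j)}$. Thus the map $E\mapsto(M_1,\dots,M_k)$ is injective. By (1), the entry of this column in the row belonging to a constraint $E_{ij}\ge0$ is $tE_{ij}/2$. This gives the second condition in the definition of realization.

### Step 5. Every factorization arises in this way

Write a given size-$k$ nonnegative factorization as $M=PQ$, with inner dimension $k$. Since $\operatorname{rank}M=k$, the matrices $P$, $M$ and $W$ have the same column space, and $Q$, $M$ and $H$ have the same row space. Thus $P=WX$ and $Q=YH$, where $XY=I$.

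Each column $x$ of $X$ is nonzero and has nonnegative inner product with every basic vector. These inner products are not all zero, and they sum to $(1+kt)\sum_i x_i$. Hence $\sum_i x_i>0$. The same holds for the rows of $Y$.

After normalizing these columns and rows, the terms of the factorization are $\lambda_rWx^{(r)}y^{(r)T}H$, where $\lambda_r>0$, each pair $x^{(r)},y^{(r)}$ satisfies the hypotheses of Lemma 5, and
$$I=\sum_{r=1}^k\lambda_r\,x^{(r)}y^{(r)T}.\tag{4}$$
Summing all entries of (4) gives $k=\sum_r\lambda_r$. Taking the trace gives $k=\sum_r\lambda_r\,x^{(r)}\cdot y^{(r)}$. So equality holds in Lemma 5 for every $r$.

The diagonal of $x^{(r)}y^{(r)T}$ is therefore a standard basis vector $e_{j(r)}$. Comparing diagonals in (4) shows that $r\mapsto j(r)$ is a bijection and that every $\lambda_r$ equals 1. Renumber the terms so that $j(r)=r$.

The $x^{(r)}$ are now the columns of a matrix $I+tE$, where $E$ has zero diagonal and zero column sums. The $y^{(r)}$ are the rows of a matrix $I-tG$, where $G$ has zero diagonal and zero row sums. By (1), $E$ satisfies all column constraints of $\mathcal L$, and $G$ satisfies all row constraints. In particular, both are supported on the blocks $(1,2)$ and $(2,3)$.

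Equation (4) reads $(I+tE)(I-tG)=I$, that is,
$$E-G=tEG.$$
The left side is supported on the blocks $(1,2)$ and $(2,3)$, and the right side on the block $(1,3)$. So both sides vanish. Hence $E=G$ satisfies $\mathcal L$ and $E^2=0$, and the given factorization is (3). This proves Proposition 4. ∎

## 3. Wiring

We next allow equalities between arbitrary entries, at the cost of a constant factor in the rank. The argument is the classical routing of a permutation by edge colouring, as used for Clos networks.

Consider a $q\times q$ array $T$ in which each cell holds $L$ values. A *position* is a triple in $[q]\times[q]\times[L]$. We will use $L=1$ for matrices, and larger $L$ in Section 5.

**Lemma 6.** Let an equivalence relation on the positions of $T$ be given. Extend $T$ to a $2q\times2q$ array
$$\begin{pmatrix}T&T_1\\T_3&T_2\end{pmatrix}.$$
In polynomial time one can list $4q^2L$ equalities, each between positions whose cells share a row or a column, with the following property. A filling of $T$ extends to a filling satisfying these equalities if and only if it is constant on equivalence classes. The extension is then unique, consists of copies of values of $T$, and has $T_1=T$.

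*Proof.* Let $\pi$ be a permutation of the positions whose cycles are the equivalence classes. Form a bipartite multigraph on two copies of $[q]$ with one edge for each position $P$, joining the column of $P$ to the column of $\pi P$. This graph is $qL$-regular. By König's theorem it splits into $qL$ perfect matchings, which can be found in polynomial time. Label the matchings by the elements of $[q]\times[L]$.

If the edge of $P$ joins $j$ to $j'$ and has label $(r,b)$, impose
$$T(P)=T_1(P)=T_2(r,j,b)=T_3(r,j',b)=T(\pi P).$$
Consecutive positions in this chain share a row, a column, a row and a column, respectively. Every position of $T_1,T_2,T_3$ occurs in exactly one chain. So the chains determine the extension, and the only conditions they put on $T$ are $T(P)=T(\pi P)$. ∎

A *matrix program of order $p$* has four $p\times p$ matrices of unknowns $U,V,Z,R$, with entries in $[-1,1]$. Its constraints are:

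- the equation $UV=Z$;
- line constraints, each on one of the four matrices;
- equalities between arbitrary pairs of unknowns.

**Proposition 7.** A matrix program of order $p$ with $\nu$ line constraints is realized in rank $26p$ by a matrix with $O(\nu+p^2)$ rows and columns.

*Proof.* Form the $3p\times3p$ matrix
$$T=\begin{pmatrix}V&I&0\\Z&U&0\\0&0&R\end{pmatrix},$$
whose constant entries are fixed by one-entry constraints. Apply Lemma 6, with $L=1$, to the equivalence relation generated by the required equalities. This gives a $6p\times6p$ matrix $B$ subject only to line constraints.

Let $A=(U'\ \ {-I}\ \ 0)$ have size $p\times6p$, where $U'$ is a new $p\times p$ matrix of unknowns. Since $T_1=T$, the product $AB$ consists of two copies of
$$(\,U'V-Z\quad U'-U\quad0\,).$$
So $AB=0$ says exactly that $U'=U$ and $UV=Z$. Apply Proposition 4, with $k=2(p+6p+6p)$. ∎

Both constructions are explicit. Each entry of $M$ is an inner product of two vectors of length $k$, each of which is either fixed or read off from one constraint. Over $\mathbb Q$ they run in polynomial time.

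## 4. Universality

### Proof of Theorem 1

We fit up to $s$ independent multiplications into one matrix product of order $s^{1/2+o(1)}$. The use of progression-free sets for such purposes goes back to Ruzsa and Szemerédi [RS] and to Coppersmith and Winograd [CW].

Behrend [B] constructed, for every $h\ge2$, a set $\Lambda\subseteq[h]$ of size at least $h\,2^{-O(\sqrt{\log h})}$ with no nontrivial three-term arithmetic progression. His construction takes time polynomial in $h$. Choose $h\le\sqrt s\cdot2^{O(\sqrt{\log s})}$ with $h|\Lambda|\ge s$, and put $p=3h$.

Evaluate the circuit with every input replaced by 1 and every constant by its absolute value. Let $\Gamma_0\ge1$ be an element of $F$ bounding all the resulting node values. Then $\Gamma_0$ bounds the absolute value of every node on the unit cube over any $K$. Put $\Gamma=p\Gamma_0$.

We define a matrix program of order $p$. Give each node $v$ three entries $z_v,z_v',z_v''$ in a common row of $R$, using disjoint triples for different nodes. There is room for $3h^2\ge s$ triples. Give the multiplication nodes distinct pairs $(i,\lambda)\in[h]\times\Lambda$. Impose the following constraints.

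- For an input node: $0\le z_v\le1/\Gamma$.
- For a constant node with value $c$: $\Gamma z_v=c$.
- For an addition node $v=a+b$: $z_v'=z_a$, $z_v''=z_b$ and $z_v=z_v'+z_v''$.
- For a multiplication node $v=ab$ with pair $(i,\lambda)$:
$$U_{i,i+\lambda}=z_a,\qquad V_{i+\lambda,i+2\lambda}=z_b,\qquad z_v'=Z_{i,i+2\lambda},\qquad z_v=\Gamma z_v'.$$
- For a node computing one of $f_1,\dots,f_m$: $z_v\ge0$.
- All entries of $U,V,R$ that do not occur in the constraints above are zero.

Each constraint is a line constraint or an equality between two unknowns. Different multiplication nodes use different entries of $U$ and different entries of $V$.

Consider a multiplication node $v=ab$ with pair $(i,\lambda)$. A term $U_{ij}V_{j,i+2\lambda}$ can be nonzero only if both $j-i$ and $i+2\lambda-j$ belong to $\Lambda$. These two numbers have average $\lambda\in\Lambda$, so both equal $\lambda$. Therefore $Z_{i,i+2\lambda}=z_az_b$, and $\Gamma z_v=(\Gamma z_a)(\Gamma z_b)$.

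Given a solution, let $x$ be the vector of the numbers $\Gamma z_v$ at the input nodes. By induction, $\Gamma z_v$ is the value of node $v$ at $x$, for every $v$. Hence $x\in S(K)$, and every unknown is a fixed polynomial in $x$.

Conversely, for $x\in S(K)$ these polynomials give a solution. The bounds hold because $|z_v|\le1/p$, so the entries of $Z=UV$ also have absolute value at most $1/p$.

The program has $O(p^2)$ line constraints. Proposition 7 now gives statements (1) and (2) of the theorem, with $k=26p$. It also places positive multiples of $x_1,\dots,x_n$ in different rows of the $M_j$. Rescaling these rows in $M$ and in all the $M_j$ gives statement (3). Positive rescaling preserves the lexicographic order.

Finally, suppose rational polynomials are given as lists of monomials in binary. Repeated squaring gives a circuit of polynomial size. For this circuit we may take $\Gamma_0$ to be 1 plus the sum of the absolute values of all coefficients. So the construction takes polynomial time. ∎

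### Proof of Corollary 2

**(a)** Membership in $\exists\mathbb R$ is clear. By [AAM], it is $\exists\mathbb R$-complete to decide whether a system of equations of the forms $x=1$, $x+y=z$ and $xy=1$ has a solution in $[1/2,2]^n$.

Substitute $x=2x'$ for each variable and add the inequalities $4x'-1\ge0$. We obtain a set $S$ as in Theorem 1, described by a circuit with bounded integer constants and with $\Gamma_0$ an absolute integer constant. The resulting $M$ has nonnegative rank $k$ if and only if $S(\mathbb R)\ne\emptyset$.

Every line constraint in this construction is proportional to one with integer coefficients of size $O(k)$. Hence each row of $W$ and each column of $H$ has a positive multiple with integer entries of size $k^{O(1)}$. Using these multiples rescales the rows and columns of $M$, which does not change the answer.

**(b)** Let $f$ be the minimal polynomial of $\alpha$ over $F$. For $1\le i\le\deg f$, the derivative $f^{(i)}$ vanishes at no root of $f$. Let $\sigma_i$ be the sign of $f^{(i)}(\alpha)$. By Thom's lemma [BCR], distinct roots of $f$ in $\overline F$ have distinct sequences of derivative signs. So $\alpha$ is the only solution in $\overline F$ of
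$$f(\xi)=0,\qquad\sigma_if^{(i)}(\xi)\ge0\quad(1\le i\le\deg f).$$
Choose $C\in F$ with $C>|\alpha|$, substitute $\xi=C(2x-1)$, and apply Theorem 1.

**(c)** A compact semialgebraic set is homeomorphic to a finite simplicial complex [BCR]. A complex on the vertex set $[n]$ is the subset of $[0,1]^n$ defined by $\sum_i x_i=1$ and by $\prod_{i\in\sigma}x_i=0$ for all nonfaces $\sigma$. The bijection of Theorem 1 is polynomial and its inverse is a coordinate projection, so it is a homeomorphism.

**(d)** Membership in $\exists\mathbb R$ is clear. Take $S$ from (a), with defining polynomials $f_l$. Consider the points $(x,\tau)\in[0,1]^{n+1}$ with
$$\tau(1-\tau)=0,\qquad(1-\tau)x_i=0,\qquad\tau f_l(x)\ge0\qquad\text{for all }i,l.$$
They form the set $\{0\}\cup(S\times\{1\})$. Apply Theorem 1 to it. The factorization corresponding to $0$ is rational and can be computed in polynomial time from (3). There is another factorization exactly when $S(\mathbb R)\ne\emptyset$. ∎

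## 5. The tight lower bound

In this section $F=\mathbb Q$ and $K=\mathbb R$. We need $\Omega(k^2)$ multiplications, so we cannot afford the loss in Behrend's bound. Approximate products suffice, and we obtain them from the quadratic weights in Strassen's degeneration of matrix multiplication [St].

**Proposition 8.** Fix $q\ge1$. Given a 3-CNF formula $\varphi$ with $\mu$ clauses, one can compute in time $O_q(2^{15\mu/q^2})$ a positive rational matrix of rank $208q$ whose nonnegative rank equals its rank if and only if $\varphi$ is satisfiable.

*Proof.* Put $L=3\lceil\mu/q^2\rceil$, $D=2^L$ and $g=2q$.

**A grid problem.** Take a $q\times q$ array with $L$ bits in each cell. Give each clause three positions of its own within a single cell, to hold the values of its variables. Declare two positions equivalent when they hold the same variable, and apply Lemma 6. Read the content of each cell of the resulting $g\times g$ array as an integer in $\{0,\dots,D-1\}$.

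Then $\varphi$ is satisfiable if and only if the cells can be given values avoiding a list of *forbidden patterns* of the form

> cell $C$ has value $v$ and cell $C'$ has value $v'$,

where $C$ and $C'$ share a row or a column. The clauses are expressed by patterns with $C=C'$ and $v=v'$. There are at most $2g^3D^2$ patterns.

**Approximate squares.** We build a matrix program of order $p=4g$. Put
$$\varepsilon=\frac1{20D},\qquad\omega_{il}=\frac{\varepsilon^{(i-l)^2}}{p}\quad(i,l\in[g]).$$
Each cell $(i,l)$ gets two unknowns $\xi_{il}$ and $\eta_{il}$, with $0\le\xi_{il}\le1-1/D$. Using equalities between unknowns, let the upper left $2g\times2g$ corner of $R$ consist of the blocks
$$\begin{pmatrix}\xi_{il}&\eta_{il}\\\eta_{il}&\xi_{il}\end{pmatrix}.$$
If two cells share a row or a column, any affine inequality in their four unknowns is then a line constraint on $R$.

For $i\in[g]$, call the remaining $2g$ entries in row $2i-1$ of $R$ by the names $u_{il},z_{il}$, where $l\in[g]$. Impose
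$$u_{il}=\omega_{il}\xi_{il},\qquad z_{il}=\omega_{il}^2\eta_{il},\qquad U_{i,i+l}=V_{i+l,l}=u_{il},\qquad Z_{il}=z_{il}.$$
Set all other entries of $U,V,R$ to zero.

For $i,l\in[g]$ we have $(UV)_{il}=\sum_du_{i,l+d}\,u_{i+d,l}$, summed over the integers $d$ with $i+d,\,l+d\in[g]$. Also $\omega_{i,l+d}\,\omega_{i+d,l}=\omega_{il}^2\,\varepsilon^{2d^2}$. So $UV=Z$ gives
$$\eta_{il}=\xi_{il}^2+\sum_{d\ne0}\varepsilon^{2d^2}\xi_{i,l+d}\,\xi_{i+d,l}.$$
The last sum is nonnegative and at most $2\varepsilon^2/(1-\varepsilon^2)\le4\varepsilon^2$. For a cell $C$, write $a_C=D\xi_C$ and $b_C=D^2\eta_C$. Then
$$a_C^2\le b_C\le a_C^2+\tfrac1{100}.\tag{5}$$

Every choice of numbers $a_C\in[0,D-1]$ extends to a solution of the constraints so far. Indeed, the equations determine all other unknowns, (5) gives $0\le\eta_C\le1$, and the entries of $U$, $V$ and $UV$ lie in $[0,1/p]$.

**The discrete constraints.** For every cell $C$ and every $v\in\{0,\dots,D-2\}$, add the line constraint
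$$b_C-(2v+1)a_C+v(v+1)\ge0.\tag{6}$$
For every forbidden pattern, add the line constraint
$$(b_C-2va_C+v^2)+(b_{C'}-2v'a_{C'}+v'^2)\ge1.\tag{7}$$

Suppose that integer values $a_C$ avoid all forbidden patterns. By (5), the left side of (6) is at least $(a_C-v)(a_C-v-1)\ge0$. The left side of (7) is at least $(a_C-v)^2+(a_{C'}-v')^2\ge1$. So the program has a solution.

Conversely, take any solution. For a cell $C$, choose $v\in\{0,\dots,D-2\}$ with $v\le a_C\le v+1$. By (5) and (6),
$$(a_C-v)(v+1-a_C)\le\tfrac1{100}.$$
So $a_C$ is within $1/50$ of an integer. Round every $a_C$ to the nearest integer. If the rounded values contained a forbidden pattern, then by (5) the left side of (7) would be at most $2\left(\frac1{2500}+\frac1{100}\right)<1$, a contradiction. Hence $\varphi$ is satisfiable.

**Size.** Proposition 7 realizes the program in rank $26p=208q$. The matrix has $O_q(D^2)$ rows and columns. Each entry has $O_q(\log D)$ bits and is computed in time polynomial in $\log D$. The total time is therefore $O_q(D^5)$. Finally, $D\le8\cdot2^{3\mu/q^2}$. ∎

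### Proof of Theorem 3

By the sparsification lemma [IPZ], ETH gives a constant $\delta>0$ such that satisfiability of 3-CNF formulas with $\mu$ clauses cannot be decided in time $O(2^{\delta\mu})$. Put $c=\delta/(15\cdot416^2)$.

Let $k$ be large enough that $q=\lfloor k/208\rfloor$ is positive and satisfies $15/q^2\le\delta$. Note that $k\le416q$.

Given a formula, compute the matrix of Proposition 8 and take its direct sum with the identity matrix of order $k-208q$. Rank and nonnegative rank are both additive under direct sums. We obtain a matrix of rank $k$ and bit length $N=O_k(2^{15\mu/q^2})$, whose nonnegative rank is $k$ exactly when the formula is satisfiable.

An algorithm with running time $O(N^{ck^2})$ would then decide satisfiability in time
$$O_k\big(2^{15\mu/q^2}+2^{15c\mu k^2/q^2}\big)=O_k(2^{\delta\mu}).$$
Since $k$ is fixed, this contradicts the choice of $\delta$. ∎

## 6. Remaining questions

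We do not know whether the factor $2^{O(\sqrt{\log s})}$ in Theorem 1 can be removed. Our results also do not determine the complexity of nonnegative rank when the ordinary rank is bounded and the number of terms is not, another question mentioned in [S1].
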